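\documentclass[10pt]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[all]{xy}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\HH}{\mathbf H}
\newcommand{\DD}{\mathbf D}
\newcommand{\so}{\mathscr O}
\newcommand{\sg}{\mathscr G}
\newcommand{\sv}{\mathscr V}
\newcommand{\sw}{\mathscr W}
\newcommand{\wh}{\widehat}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sol}{Sol}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\cl}{cl}
\newcommand{\eet}{\text{\rm \'et}}
\newcommand{\proeet}{\text{\rm pro\'et}}
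\newcommand{\dr}{{\rm dR}}

\begin{document}
\title[Galois multiplicities in the Drinfeld tower]{Galois multiplicities in the Drinfeld tower over an arbitrary $p$-adic field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the multiplicity spaces of Galois representations in the $p$-adic \'etale cohomology of the Drinfeld tower for ${\rm GL}_2(F)$, for every $p$-adic field $F$, every $p$, and every level. They define an exact and fully faithful functor to unitary Banach representations, whose smooth vectors give the classical local Langlands correspondence. Every two-dimensional supercuspidal representation of weights $0,1$ occurs. If $F\neq\Q_p$, none of the resulting Banach representations is admissible. The main input is an independence theorem for the Hodge filtrations attached to the different embeddings of $F$.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
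\tableofcontents

\section{Introduction}
Let $F$ be an extension of $\Q_p$ of degree $d<\infty$, with uniformizer $\varpi$. Let $C=\wh{\ov F}$ and $\sg_F=\Gal(\ov F/F)$. Put $G={\rm GL}_2(F)$, and let $\check G$ be the unit group of the quaternion division algebra over $F$. Coefficients are taken in a sufficiently large finite extension $L$ of $\Q_p$, and $\sigma$ runs over the $d$ embeddings $F\to L$.

\subsection{The $p$-adic \'etale cohomology of the Drinfeld tower}
The question behind the work of Colmez, Dospinescu and Nizio{\l} on Stein spaces \cite{CDN2} is whether the $p$-adic \'etale cohomology of $p$-adic symmetric spaces realizes a $p$-adic local Langlands correspondence. For the half-spaces themselves, they found only Steinberg representations and Tate twists. For the tower $(\mathscr M_n)$ of coverings of the half-plane over $\Q_p$, they showed in \cite{CDN1} that the multiplicity of a supercuspidal Galois representation $V$ is dual to the Banach representation $\Pi(V)$ of the $p$-adic Langlands correspondence. They proposed to use this formula as a definition over other fields. Their proof relies on the correspondence for ${\rm GL}_2(\Q_p)$, through \cite{DL}, so it does not say what the definition produces when $F\ne\Q_p$. This paper answers that question for the tower of dimension one.

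Let $M$ be a supercuspidal $L$-$(\varphi,N,\sg_F)$-module: it has rank $2$, slope $1/2$, and an absolutely irreducible Weil--Deligne representation. Let $\pi={\rm LL}(M)$ and $\rho={\rm JL}(M)$ be the associated smooth representations of $G$ and $\check G$, normalized as in \cite{CDN1}. After an unramified twist, the central element $\varpi$ acts trivially on both. Let $X=\mathscr M_n/\varpi^{\Z}$, with $n$ at least the level of $\rho$. It is a curve over $F$. Set
$$\HH:=\Hom_{\check G}\big(\rho,H^1_{\eet}(X_C,L(1))\big).$$
Let $\Rep_M$ be the category of de Rham $L$-representations $V$ of $\sg_F$ with Hodge--Tate weights in $\{0,1\}$ such that $D_{\rm pst}(V(-1))$ is a sum of copies of $M$.

\begin{theorem}\label{intro1}
Let $V\in\Rep_M$ be of dimension $2$, with weights $0$ and $1$ at every $\sigma$. Then $\Hom_{\sg_F}(V,\HH)$ is the dual of a unitary Banach representation $\Pi(V)$ of $G$, and:
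\begin{enumerate}
\item $\Pi(V)\neq0$. Its smooth vectors are dense and form the representation ${\rm LL}(M)$.
\item $\End_G\Pi(V)=L$, and $\Pi(V)$ determines $V$.
\item $\Pi(V)$ is admissible if and only if $F=\Q_p$.
\end{enumerate}
\end{theorem}

So, over every $F$, the \'etale cohomology gives an injective correspondence that refines the classical one. It takes admissible values only over $\Q_p$.

\begin{remark}
For $F=\Q_p$ the theorem follows from \cite[Th.~0.2]{CDN1} and the known properties of the $p$-adic correspondence; see \cite{Van} for higher weights. For $F\neq\Q_p$, the closest earlier result is in \cite{CDN3}: the multiplicity of \emph{some} mod $p$ representation is not admissible. The de Rham complex and the pro-\'etale multiplicities, which lead to locally analytic representations, have been studied over general $F$ by Qiu--Su \cite{QS} and Su \cite{Su}.
\end{remark}

\subsection{A presentation of the multiplicity spaces}
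Theorem \ref{intro1} rests on a description of the multiplicity of an arbitrary finite-dimensional representation $V$. Say that $V$ \emph{occurs} if it embeds in $\HH^k$ for some $k$. Every $V$ has the same multiplicity as its largest occurring quotient, so only occurring representations need to be considered.

Write $M_{\dr}=\bigoplus_\sigma M_\sigma$, with $\dim_LM_\sigma=2$. An object $V$ of $\Rep_M$ is determined by the vector space $A$ such that $D_{\rm pst}(V(-1))=A\otimes M$, together with its Hodge filtrations $B_\sigma\subset A\otimes M_\sigma$. Let $\wh\pi$ be the universal unitary completion of $\pi$. Let $\Omega^0_\sigma$ be the Banach space of $1$-forms on $X\otimes_{F,\sigma}L$, of type $\rho^\vee$, that tend to $0$ at infinity. We will construct a class map $\Omega^0_\sigma\to M_\sigma^*\otimes\wh\pi$.

\begin{theorem}\label{intro2}
\begin{enumerate}
\item Every representation that occurs belongs to $\Rep_M$.
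\item If $V$ occurs, then $\Hom_{\sg_F}(V,\HH)=\Pi(V)^*$, where $\Pi(V)$ sits in an exact sequence of unitary Banach representations
$$0\to\bigoplus_\sigma B_\sigma\otimes\Omega^0_\sigma\to A\otimes\wh\pi\to\Pi(V)\to0.$$
The space of smooth vectors of $\Pi(V)$ is $A\otimes\pi$.
\item The representations that occur are stable under extensions in $\Rep_M$. On them, the functor $V\mapsto\Pi(V)$ is exact and fully faithful.
\item Fix $A$ and the dimensions of the $B_\sigma$. The filtrations $(B_\sigma)$ of the representations that occur form an open set of $L$-points of the product of Grassmannians. Within the locus of irreducible representations, this set is also closed.
\item If $F\neq\Q_p$ and $V\neq0$ occurs, then $\Pi(V)$ is not admissible.
\end{enumerate}
\end{theorem}

\begin{remark}
{\rm (i)} The essential point in (2) is exactness on the left. The $d$ families of relations imposed by the $d$ embeddings satisfy no relations among themselves. In particular, there are no Koszul relations of the kind that commuting Hodge parameters would give.

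{\rm (ii)} If $F\neq\Q_p$, the open sets in (4) contain irreducible representations of every even dimension (Corollary \ref{large}). We do not determine these open sets completely, except in the case of Theorem \ref{intro1}. We prove nothing about the tower for ${\rm GL}_n$, $n\geq3$.
\end{remark}

\subsection{Proof of Theorem \ref{intro2}}
The fundamental diagram of \cite{CDN1,CDN2} identifies $\Hom_{\sg_F}(V,\HH)$ with the space of functionals $\lambda$ on $A\otimes\wh\pi$ that kill the image of each $B_\sigma\otimes\Omega^0_\sigma$. Such a $\lambda$ comes with bounded $1$-forms $\eta_\sigma$.

Suppose that $(\omega_\sigma)$ maps to $0$ in $A\otimes\wh\pi$. Cut the Bruhat--Tits tree at an edge, keep the part of $\omega_\sigma$ on one side, and pair it with $g\lambda$, for $g$ close to $1$. The result is a $\sigma$-analytic function of $g$, and the sum of these $d$ functions is constant. Functions that are analytic for different embeddings are independent, so each derivative vanishes. These derivatives are the residues of the quadratic differentials $\omega_\sigma\eta_\sigma$. A bounded quadratic differential is determined by its residues, and it follows that $\omega_\sigma=0$. The computation is modeled on Schiffer's variation of a Riemann surface.

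A quantitative form of the argument (Theorem \ref{key}) gives the presentation. For (1) we map $\Pi(V)$ to finite-dimensional representations of a Schottky group. For (5) we use, as in \cite{CDN3}, the theorem of Schraen and Wu that supersingular representations are not finitely presented.

\subsection{Proof of Theorem \ref{intro1}}
Given Theorem \ref{intro2}, it remains to show that $V$ occurs. Occurrence is a closed condition, and it holds for local components of Hilbert modular forms. We show that these are $p$-adically dense, by realizing $V$ in an abelian variety and applying Taylor's method of potential modularity \cite{Tay}.

\subsubsection*{Notation and conventions}
Tensor products without subscript are over $L$, and $(-)^*$ is the continuous dual. We write $\varpi_L$ and $k_L$ for a uniformizer and the residue field of $L$. The cyclotomic character $\varepsilon$ has weight $1$. The notation $x\ll y$ means $x\leq cy$, where the constant $c$ does not depend on the variable forms, functionals, vertices or edges. A vector is \emph{$G$-bounded} if its orbit is bounded.

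\section{Review of the cohomology of the Drinfeld tower}
We recall what we need from \cite{CDN1}, and then express multiplicities in terms of differential forms.

\subsection{The bundles $\sv_\sigma$}\label{bundles}
Let $\mathbb H$ be the Drinfeld half-plane and $\mathbb H_\sigma=\mathbb H\otimes_{F,\sigma}L$. The map $X\to\mathbb H$ is a $G$-equivariant finite \'etale Galois covering, whose group is a quotient of $\check G$. Applying $\Hom_{\check G}(\rho,-)$ to the direct image of $\so_X$ gives an equivariant vector bundle with connection $(\sv_\sigma,d)$ on $\mathbb H_\sigma$. Its dual $\sw_\sigma$ is obtained in the same way from $\rho^\vee$. We drop $\sigma$ when it is fixed, and write $\Omega\sv=\Omega^1\otimes\sv$ and $\Omega\sw=\Omega^1\otimes\sw$.

These bundles carry $G$-invariant norms, given by an invariant norm on $\rho$ and by $\|dz\|={\rm dist}(z,F)$. A global section is bounded if and only if it is $G$-bounded. We use the following facts.
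\begin{itemize}
\item $G$ acts transitively on $\pi_0(X_C)$, and $\check G$ acts on it through the reduced norm.
\item Bounded functions on $X_C$ are locally constant \cite[Rem.~0.10 and App.~A]{CDN1}. Since $\dim\rho>1$, the bundles $\sv$ and $\sw$ have no nonzero global section that is bounded or horizontal.
\item On sections over a given affinoid, a small open subgroup of ${\rm SL}_2(F)$ acts $\sigma$-analytically. The Lie algebra acts by Lie derivatives along the vector fields $u(z)\partial_z$, with $\deg u\leq2$. This is clear on $\mathbb H$, and it lifts along the \'etale map $X\to\mathbb H$.
\end{itemize}

By \cite{Kut}, $\pi$ is compactly induced from the stabilizer of a vertex or of an edge of the Bruhat--Tits tree $\mathscr T$. So $\pi=\bigoplus_a\pi_a$, where $a$ runs over the vertices or over the edges, and $\dim\pi_a<\infty$. The completion $\wh\pi$ consists of the families $(w_a)$ that tend to $0$, for an invariant supremum norm. Its dual $\wh\pi^*$ is the space of $G$-bounded vectors in $\pi^*=\prod_a\pi_a^*$. Since $\pi$ is admissible, the smooth vectors of $\wh\pi$ and $\wh\pi^*$ are $\pi$ and $\pi^\vee$.

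\subsection{The fundamental diagram}
Put $X^+(M)=({\bf B}^+_{\rm cris}\otimes_{\Q_p^{\rm nr}}M)^{\varphi=p}$, and write $Z[M]=\Hom_{\check G}(\rho,L\otimes_{\Q_p}Z)$.

\begin{theorem}[{\cite[Th.~0.8 and \S2]{CDN1}}]\label{fund}
There is a commutative diagram of Fr\'echet representations of $G\times\sg_F$ with exact rows
$$\xymatrix@C=.45cm@R=.5cm{
0\ar[r]&\so(X_C)[M]\ar[r]\ar@{=}[d]&H^1_{\proeet}(X_C,\Q_p(1))[M]\ar[r]\ar[d]^{\rm dlog}&X^+(M)\wh\otimes\pi^*\ar[r]\ar[d]^\theta&0\\
0\ar[r]&\so(X_C)[M]\ar[r]^-d&\Omega^1(X_C)[M]\ar[r]&(C\otimes_FM_{\dr})\wh\otimes\pi^*\ar[r]&0,}$$
and $\HH$ is the space of $G$-bounded vectors in $H^1_{\proeet}(X_C,\Q_p(1))[M]$.
\end{theorem}

By the open mapping theorem, the right square is topologically cartesian. The map $\HH\to X^+(M)\wh\otimes\pi^*$ is injective, because its kernel consists of bounded functions. Taking Galois invariants in the bottom row gives, for each $\sigma$, an exact sequence of Fr\'echet spaces
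\begin{equation}\label{dR}
0\to\sv(\mathbb H_\sigma)\xrightarrow{d}\Omega\sv(\mathbb H_\sigma)\xrightarrow{\eta\mapsto[\eta]}M_\sigma\otimes\pi^*\to0.
\end{equation}
Let $\Omega^b_\sigma\subset\Omega\sv(\mathbb H_\sigma)$ be the space of bounded forms. Since $d$ is a closed embedding, the primitive of a bounded exact form is bounded, hence zero. So $\eta\mapsto[\eta]$ embeds $\Omega^b_\sigma$ in $M_\sigma\otimes\wh\pi^*$.

\subsection{Multiplicities as spaces of solutions}
A \emph{datum} $\DD=(A,(B_\sigma))$ is a finite-dimensional $L$-vector space $A$ with subspaces $B_\sigma\subset A\otimes M_\sigma$. Put $B=\bigoplus B_\sigma\subset A\otimes M_{\dr}$, and define
\begin{align*}
V(\DD)&=\{x\in A\otimes X^+(M):\ \theta(x)\in C\otimes_FB\},\\
\Sol(\DD)&=\{\lambda\in\Hom(A,\wh\pi^*):\ (\lambda\otimes1)(B_\sigma)\subset[\Omega^b_\sigma]\text{ for all }\sigma\}.
\end{align*}
A solution $\lambda$ determines forms $\eta_\sigma(\lambda)\in B_\sigma^*\otimes\Omega^b_\sigma$. We say that $\DD$ is \emph{realized} if the solutions have no common kernel in $A$.

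We regard $\DD$ as the filtered module $A\otimes M$ with ${\rm Fil}^0=A\otimes M_{\dr}$, ${\rm Fil}^1=B$ and ${\rm Fil}^2=0$. By \cite{CF}, the functor $\DD\mapsto V(\DD)$ is an exact equivalence from weakly admissible data to $\Rep_M$. Weakly admissible data satisfy $\sum_\sigma\dim B_\sigma=d\dim A$.

Now let $V$ be any finite-dimensional representation of $\sg_F$. The space $A=\Hom_{\sg_F}(V,X^+(M))^*$ is finite-dimensional, and there is a tautological map $V\to A\otimes X^+(M)$. Let $B$ be the smallest $L\otimes_{\Q_p}F$-submodule of $A\otimes M_{\dr}$ such that $\theta(V)\subset C\otimes_FB$. We obtain a datum $\DD_V$ and a map $V\to V(\DD_V)$. If $V\in\Rep_M$, then $\DD_V$ is the weakly admissible datum of $V$, by the crystalline comparison isomorphism and the Hodge--Tate decomposition.

\begin{proposition}\label{dictionary}
\begin{enumerate}
\item For $\lambda\in\Sol(\DD)$, the map $\lambda\otimes1:V(\DD)\to X^+(M)\wh\otimes\pi^*$ lifts uniquely to a map $V(\DD)\to\HH$. The lift is $\sg_F$-equivariant.
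\item For every $V$, this gives a $G$-equivariant bijection $\Sol(\DD_V)\simeq\Hom_{\sg_F}(V,\HH)$.
\end{enumerate}
\end{proposition}
\begin{proof}
If $x\in V(\DD)$, then $(\lambda\otimes1)\theta(x)$ is the class of an element of $C\otimes_F\bigoplus_\sigma\Omega^b_\sigma$. The cartesian square gives a $G$-bounded pro-\'etale class lifting $(\lambda\otimes1)x$. Uniqueness, and hence equivariance, follow from the injectivity of $\HH\to X^+(M)\wh\otimes\pi^*$.

Conversely, let $u:V\to\HH$ be equivariant. Its composite with $\HH\to X^+(M)\wh\otimes\pi^*=\Hom(\pi,X^+(M))$ is given by a unique linear map $\lambda:A\to\pi^*$. The values of $\lambda$ are $G$-bounded, because those of $u$ are. The module $B$ is spanned by the elements $(\ell\otimes1)\theta(x)$, where $x\in V$ and $\ell:C\to F$ is continuous and $F$-linear. The map $\lambda\otimes1$ sends such an element to the class of the bounded form $(\ell\otimes1)({\rm dlog}\,u(x))$. So $\lambda\in\Sol(\DD_V)$.
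\end{proof}

\section{Differential forms vanishing at infinity}
In this section $\sigma$ is fixed. We describe the annihilator of $[\Omega^b]$ in $M_\sigma^*\otimes\wh\pi$.

\subsection{Cochains on the tree}\label{cochains}
For a vertex $v$ of $\mathscr T$, let $U_v\subset\mathbb H_\sigma$ be the preimage of the closed ball of radius $1/2$ about $v$. For an edge $e$ with ends $v,v'$, put $U_e=U_v\cap U_{v'}$. It is a circle $|z-a|=r$, with $a\in\sigma(F)$ and $r\in|\varpi|^{1/2+\Z}$.

We orient the edges from even to odd vertices. This fixes the residue maps $\Res_e:\Omega^1(U_e)\to L$ and the \v Cech differential $\delta$. The residue theorem says that $\sum_{e\ni v}\Res_e\alpha=0$ for $\alpha\in\Omega^1(U_v)$.

For a bundle $\mathscr E$, put $C^0(\mathscr E)=\bigoplus_v\mathscr E(U_v)$ and $C^1(\mathscr E)=\bigoplus_e\mathscr E(U_e)$. A hat denotes completion for the supremum norm. The map $\delta:C^0(\mathscr E)\to C^1(\mathscr E)$ is injective, with cokernel $H^1_c(\mathbb H_\sigma,\mathscr E)$. By Serre duality \cite{vdP,Bey}, the pairing
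$$\langle f,\eta\rangle=\sum_e\Res_e(f_e\eta)$$
makes this cokernel and $(\Omega^1\otimes\mathscr E^\vee)(\mathbb H_\sigma)$ the duals of each other.

Consider the complex
$$K^0=C^0(\sw),\qquad K^1=C^0(\Omega\sw)\oplus C^1(\sw),\qquad K^2=C^1(\Omega\sw),$$
with $Dh=(dh,\delta h)$ and $D(\alpha,f)=\delta\alpha-df$. Let $Z\subset K^1$ be the space of cocycles. Dualizing \eqref{dR} shows that $H^2(K)=0$, and gives a $G$-equivariant isomorphism
\begin{equation}\label{pairing}
\cl:Z/DK^0\xrightarrow{\sim}M_\sigma^*\otimes\pi,\qquad\langle\cl(\alpha,f),[\eta]\rangle=\langle f,\eta\rangle.
\end{equation}

Fix a torsion-free discrete cocompact subgroup $\Gamma\subset{\rm SL}_2(F)$. It is free of finite rank, and acts freely on $\mathscr T$ with finite quotient. By Baire's theorem, each Banach space $\Omega\sw(U_e)\subset K^2$ lies in the image of the cochains supported in some finite subtree. Surjections of $L$-Banach spaces split. Choosing a splitting for one edge in each $\Gamma$-orbit, we obtain a bounded $\Gamma$-equivariant map
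$$\kappa:K^2\to K^1,\qquad D\kappa=1.$$
We extend $\cl$ to all of $K^1$ by $\cl(y)=\cl(y-\kappa Dy)$. Since $\pi$ has countable dimension, $\cl$ is continuous of finite rank on each Banach summand of $K^1$, again by Baire's theorem.

By $\Gamma$-equivariance, $\kappa$ and $\cl$ are therefore bounded and of \emph{finite propagation}: they enlarge supports in $\mathscr T$ by at most a fixed distance $R$. They extend to the completions. Let $\wh Z$ be the space of cocycles in $\wh K^1$. The projection $1-\kappa D$ shows that $Z$ is dense in $\wh Z$. Hence $\cl$ is $G$-equivariant on $\wh Z$, and the formula in \eqref{pairing} holds for $(\alpha,f)\in\wh Z$ and $\eta\in\Omega^b$.

\subsection{Three inequalities}
Let $\mathfrak g_e\subset\mathfrak{sl}_2(F)$ be the Iwahori lattice attached to the edge $e$. We write $\iota_\xi$ for contraction with the vector field of $\xi$.

\begin{lemma}\label{ineq}
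\begin{enumerate}
\item $\|h\|\ll\|\delta h\|$ for $h\in\wh C^0(\sw)$.
\item $\|\eta\|\ll\|[\eta]\|$ for $\eta\in\Omega^b$.
\item $\|q\|\ll\sup_e\sup_{\xi\in\mathfrak g_e}|\Res_e(\iota_\xi q)|$ for bounded sections $q$ of $(\Omega^1)^{\otimes2}$ on $\mathbb H_\sigma$.
\end{enumerate}
\end{lemma}
\begin{proof}
Both sides of each inequality are $G$-invariant. If one of them fails, there is a sequence of elements of norm $\leq1$ whose norms on a fixed $U_{v_0}$ are bounded below, and for which the right side tends to $0$.

Let $Y_j$ be the union of the $U_v$ for $v$ at distance $\leq j$ from $v_0$. It is an affinoid, and restriction of sections from $Y_{j+1}$ to $Y_j$ is compact. In case (1), Tate's acyclicity theorem and the open mapping theorem show that on each $Y_j$ our cochains differ from true sections by a sequence tending to $0$. So in all cases a subsequence converges on every $U_v$ to a nonzero bounded global section. In cases (2) and (3), the right side vanishes for this limit.

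In case (1) this is impossible by \S\ref{bundles}. In case (2) it is impossible because $\eta\mapsto[\eta]$ is injective on $\Omega^b$.

For (3) we use the Amice--V\'elu argument, as in \cite{Tei}. The limit is $\phi(z)dz^2$, where $|\phi|\ll r^{-2}$ on each circle $U_e=\{|z-a|=r\}$. Thus $\Res_e((z-a)^j\phi\,dz)$ is $O(r^{j-1})$ for all $j$, and it vanishes for $j=0,1,2$. Let $u$ be a polynomial. The residue of $u\phi\,dz$ on a circle is the sum of its residues on the circles $|z-b|=r'$ inside it. Expanding $u$ about each $b$ shows that this sum is $O(r'^2)$. Letting $r'\to0$, we see that it is zero. So $\phi$ has no principal parts and is an entire function. The bound $|\phi|\ll r^{-2}$ on $|z|=r$ forces $\phi=0$.
\end{proof}

\subsection{The representation $\Omega^0$}
Let $\Omega^0=\Omega^0_\sigma$ be the space of $\omega\in\Omega\sw(\mathbb H_\sigma)$ such that $\|\omega\|_{U_v}\to0$ as $v\to\infty$. We view it inside $\wh Z$, as the space of cocycles $(\omega,0)$.

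\begin{proposition}\label{omega}
\begin{enumerate}
\item The map $\cl:\Omega^0\to M_\sigma^*\otimes\wh\pi$ is a closed embedding, and the annihilator of its image is $[\Omega^b]$.
\item $\Omega^0$ and $\Omega^b$ have no nonzero smooth vector, and $\Omega^0\neq0$.
\item $H^1_{\rm cont}(G_0,\Omega^0)=0$ for every compact open subgroup $G_0\subset{\rm SL}_2(F)$.
\item $\Omega^0$ has an open bounded $G$-stable lattice whose reduction modulo $\varpi_L$ is finitely generated over $G$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) The $L[\Gamma]$-module $\pi$ is free of finite rank, so $\cl:Z\to M_\sigma^*\otimes\pi$ has a bounded section $\tau$. For $y\in Z$ we have $y-\tau\cl(y)=Dh$, and $\|h\|\ll\|y\|$ by Lemma \ref{ineq}(1). Completing, we get $\wh Z/D\wh K^0\simeq M_\sigma^*\otimes\wh\pi$.

By the same inequality, $H=\wh C^1(\sw)/\delta\wh C^0(\sw)$ is a Banach space. Its dual is $\Omega^b$. Indeed, by Serre duality a functional on $H$ is given by a form, and the orbit of this form is weakly bounded, hence bounded. The map $\wh Z/D\wh K^0\to H$, $(\alpha,f)\mapsto f$, has transpose $\eta\mapsto[\eta]$. The transpose is bounded below by Lemma \ref{ineq}(2), so the map is surjective. Its kernel is the image of $\Omega^0$. Finally, $\Omega^0\cap D\wh K^0=0$, since $\delta$ is injective on $\wh K^0$. We obtain an exact sequence of Banach spaces
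$$0\to\Omega^0\to M_\sigma^*\otimes\wh\pi\to H\to0,$$
and (1) follows.

(2) Write forms as $\phi\,dz$. The vector field $\xi_j=z^j\partial_z$ acts by $\phi\mapsto\partial_z(z^j\phi)$. Hence
\begin{equation}\label{borel}
\omega=\xi_1\omega-z\,\xi_0\omega
\end{equation}
for every form $\omega$ on every affinoid. So a form killed by the Lie algebra is zero. If $\Omega^0$ were zero, then $[\Omega^b]$ would contain the smooth representation $M_\sigma\otimes\pi^\vee$, by (1).

(3) Let $b$ be a continuous cocycle. On a fixed $G_0$-stable affinoid, and for $\gamma$ close to $1$, we have $b(\gamma^t)=\sum_{k\geq1}\binom tk(\gamma-1)^{k-1}b(\gamma)$. Using coordinates of the second kind on $G_0$, we see that $b$ is locally $\Q_p$-analytic there. Its derivative is a cocycle $\beta$ of the Lie algebra $L\otimes_{\Q_p}\mathfrak{sl}_2(F)=\bigoplus_{\sigma'}\mathfrak{sl}_2(L)$ with values in $\Omega\sw(\mathbb H_\sigma)$.

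The factors with $\sigma'\neq\sigma$ act by zero. So the values of $\beta$ on them are killed by the factor $\sigma$, and they vanish by \eqref{borel}. Put $\omega_0=\beta(\xi_1)-z\beta(\xi_0)$. The cocycle relation for $[\xi_0,\xi_1]=\xi_0$ gives $\beta(\xi_0)=\xi_0\omega_0$, and then $\beta(\xi_1)=\xi_1\omega_0$ by \eqref{borel}. The relation for $[\xi_0,\xi_2]=2\xi_1$ shows that $\beta(\xi_2)-\xi_2\omega_0$ is $dz$ times a horizontal section, hence zero.

Thus, on each affinoid, $b(g)-(g-1)\omega_0$ is a locally constant cocycle. Its values are smooth vectors, so $b(g)=(g-1)\omega_0$.

It remains to see that $\omega_0\in\Omega^0$. Let $\gamma_0$ be upper unipotent and $\gamma_1$ diagonal, both different from $1$ and close enough to $1$. On $\Omega\sw(U_{v_0})$, the operator $\log\gamma_i$ is a nonzero multiple of $\xi_i$, and it is the product of $\gamma_i-1$ with a bounded operator. By \eqref{borel},
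$$\|\omega\|_{U_{v_0}}\ll\max_i\|(\gamma_i-1)\omega\|_{U_{v_0}}.$$
Take for $v_0$ the standard vertex. Every vertex is $v=gv_0$ with $g\in{\rm GL}_2(\so_F)\,{\rm diag}(\varpi^j,1)$ and $j\geq0$, and for such $g$ we have $g\gamma_ig^{-1}\in G_0$. Hence $\|\omega_0\|_{U_v}\ll\sup_{\gamma\in G_0}\|b(\gamma)\|_{U_v}$. The right side tends to $0$ as $v\to\infty$, because $b(G_0)$ is a compact subset of $\Omega^0$.

(4) By the proof of (1), the map $\wh Z\to\wh C^1(\sw)$ is onto. Choose a bounded $\Gamma$-equivariant section, one edge orbit at a time. Together with $1-\kappa D$, it gives a bounded $\Gamma$-equivariant projection ${\rm pr}:\wh K^1\to\Omega^0$. For $\omega$ in the unit ball of $\Omega^0$ we have $\omega=\sum_v{\rm pr}(\omega|_{U_v})$. For fixed $v$, the restrictions $\omega|_{U_v}$ lie in a compact set. So the unit ball lies in the closed $\so_L[G]$-span of a compact subset of $\Omega^0$. This span is the required lattice.
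\end{proof}

\section{Independence of the embeddings}
For a datum $\DD$, put $Q(\DD)=\bigoplus_\sigma B_\sigma\otimes\Omega^0_\sigma$. The class maps and the contractions $M_\sigma\otimes M_\sigma^*\to L$ define a $G$-equivariant map
$$\Phi:Q(\DD)\to A\otimes\wh\pi.$$
Let $\Pi(\DD)$ be the quotient of $A\otimes\wh\pi$ by the closure of the image of $\Phi$. By Proposition \ref{omega}(1), $\Pi(\DD)^*=\Sol(\DD)$. We set $\Pi(V)=\Pi(\DD_V)$, so that $\Pi(V)^*=\Hom_{\sg_F}(V,\HH)$.

\subsection{The main estimate}
\begin{theorem}\label{key}
A datum $\DD$ is realized if and only if $\Phi$ is a closed embedding.
\end{theorem}
\begin{proof}
Suppose that $\Phi$ is a closed embedding. Since $Q(\DD)$ has no smooth vectors, $A\otimes\pi$ injects into $\Pi(\DD)$. So $\DD$ is realized, by Hahn--Banach.

Now suppose that $\DD$ is realized. For $\omega=(\omega_\sigma)\in Q(\DD)$ and $\lambda\in\Sol(\DD)$, contract $B_\sigma\otimes\sw_\sigma$ with $B_\sigma^*\otimes\sv_\sigma$ to obtain bounded quadratic differentials
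$$q_\sigma(\omega,\lambda)=\omega_\sigma\cdot\eta_\sigma(\lambda).$$

\smallskip\noindent
{\em {\rm (i)} The differentials $q_\sigma$ control $\omega$.} We claim that the forms $\eta_\sigma(\lambda)$ generate the bundle $B_\sigma^*\otimes\Omega\sv_\sigma$. They generate a subsheaf $\Omega^1\otimes\mathscr F$, where $\mathscr F\subset B_\sigma^*\otimes\sv_\sigma$ is coherent and $G$-stable. Submodules over an affinoid are closed, so $\mathscr F$ is stable under the Lie algebra, and hence under the connection.

Extend scalars to the completed algebraic closure of $L$ and pull back to $X$. Then $\sv_\sigma$ becomes the trivial connection with fiber $\rho^*$, and $\mathscr F$ is given on each connected component by a subspace of $B_\sigma^*\otimes\rho^*$. This subspace is the same on all components, because $G$ permutes them transitively. It is therefore $\check G$-stable, so it has the form $B'\otimes\rho^*$. If $b\in B_\sigma$ is orthogonal to $B'$, then $(\lambda\otimes1)b=0$ for every solution $\lambda$, and $b=0$ because $\DD$ is realized. This proves the claim.

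Finitely many solutions suffice to generate over $U_{v_0}$, and pairing with them is a split injection of projective $\so(U_{v_0})$-modules. Translating by $G$, we obtain
\begin{equation}\label{step1}
\|\omega\|\ll\sup\{\|q_\sigma(\omega,\lambda)\|:\ \sigma,\ \lambda\in\Sol(\DD),\ \|\lambda\|\leq1\}.
\end{equation}

\smallskip\noindent
{\em {\rm (ii)} Cutting the tree.} Put $w=\Phi(\omega)$. Fix a solution $\lambda$ with $\|\lambda\|\leq1$, and write $\eta_\sigma=\eta_\sigma(\lambda)$ and $q_\sigma=q_\sigma(\omega,\lambda)$. By Lemma \ref{ineq}(2), $\|\eta_\sigma\|\ll1$.

Fix an edge $e$. Removing it leaves two half-trees $\mathscr T^\pm$, where $\mathscr T^+$ contains the terminal vertex of $e$. Let $\omega^\pm$ be the $0$-cochain equal to $\omega$ on $\mathscr T^\pm$ and to $0$ elsewhere. Then $D\omega_\sigma^+$ is the cochain $\omega_\sigma|_{U_e}$, supported at $e$. Put
$$(\alpha_\sigma,f_\sigma)=\kappa(\omega_\sigma|_{U_e}).$$
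This cochain is supported within distance $R$ of $e$, and has norm $\ll\|\omega\|$.

Since $\cl$ is defined on all cochains, so is $\Phi$. By definition, $\cl(\omega^+_\sigma)$ is the class of the cocycle $\omega_\sigma^+-(\alpha_\sigma,f_\sigma)$. For $g\in G$, the functional $g\lambda$ is a solution, with forms $g\eta_\sigma$. So \eqref{pairing} gives
\begin{equation}\label{cut}
\langle\Phi(\omega^+),g\lambda\rangle=-\sum_\sigma\langle f_\sigma,g\eta_\sigma\rangle.
\end{equation}

Let $w^+$ be the sum of the components of $w$ on the cells of $\mathscr T^+$. Then $\|w^+\|\leq\|w\|$. We have $w=\Phi(\omega^+)+\Phi(\omega^-)$, and $\Phi(\omega^\pm)$ is supported within distance $R$ of $\mathscr T^\pm$. Hence $\Phi(\omega^+)-w^+$ is supported within bounded distance of $e$. It is therefore fixed by $\exp(p^s\mathfrak g_e)$, for an integer $s$ that does not depend on $e$ or $\omega$. By \eqref{cut},
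\begin{equation}\label{small}
\Big|\sum_\sigma\langle f_\sigma,(g-1)\eta_\sigma\rangle\Big|\leq\|w\|\qquad\text{for }g\in\exp(p^s\mathfrak g_e).
\end{equation}

\smallskip\noindent
{\em {\rm (iii)} Separating the embeddings.} Let $\xi\in\mathfrak g_e$ and $t\in p^s\so_F$. After increasing $s$, the element $\exp(t\xi)$ acts by the series $\sum_j\sigma(t)^j\xi^j/j!$ on sections over the circles within distance $R$ of $e$. So \eqref{small} gives
$$\Big|\sum_\sigma\sigma(t)\langle f_\sigma,\xi\eta_\sigma\rangle\Big|\ll\max(\|w\|,|t|^2\|\omega\|).$$
The constant is uniform in $e$, because there are finitely many $\Gamma$-orbits of edges. Take $t=p^kt_i$, where $k\geq s$ and $t_1,\dots,t_d$ is a basis of $\so_F$ over $\Z_p$. The matrix $(\sigma(t_i))$ is invertible. Hence, for each $\sigma$ separately,
\begin{equation}\label{step3}
|\langle f_\sigma,\xi\eta_\sigma\rangle|\ll\max(|p|^{-k}\|w\|,|p|^k\|\omega\|),
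\end{equation}
with a constant that does not depend on $k$.

\smallskip\noindent
{\em {\rm (iv)} The derivative is a residue.} We have $\xi\eta_\sigma=d(\iota_\xi\eta_\sigma)$ and $\delta\alpha_\sigma-df_\sigma=\omega_\sigma|_{U_e}$. Integration by parts gives
$$\langle f_\sigma,\xi\eta_\sigma\rangle=-\sum_{e'}\Res_{e'}(df_\sigma\cdot\iota_\xi\eta_\sigma)=\Res_e(\omega_\sigma\cdot\iota_\xi\eta_\sigma)-\sum_{e'}\Res_{e'}(\delta\alpha_\sigma\cdot\iota_\xi\eta_\sigma).$$
The last sum vanishes by the residue theorem, since $\alpha_\sigma$ has finite support. So the left side of \eqref{step3} is $|\Res_e(\iota_\xi q_\sigma)|$.

This holds for all $e$, $\xi$, $\sigma$ and $\lambda$. Lemma \ref{ineq}(3) and \eqref{step1} now give a constant $c$, independent of $k$, such that
$$\|\omega\|\leq c\max(|p|^{-k}\|w\|,|p|^k\|\omega\|).$$
Choose $k$ with $c|p|^k<1$. Then $\|\omega\|\leq c|p|^{-k}\|\Phi(\omega)\|$ for all $\omega$.
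\end{proof}

\subsection{Consequences}
\begin{corollary}\label{conseq}
\begin{enumerate}
\item If $\DD$ is realized, the space of smooth vectors of $\Pi(\DD)$ is $A\otimes\pi$.
\item The functor $\DD\mapsto\Pi(\DD)$ is fully faithful on realized data.
\item Let $0\to\DD'\to\DD\to\DD''\to0$ be exact on the spaces $A$ and $B_\sigma$. If $\DD'$ and $\DD''$ are realized, so is $\DD$, and $0\to\Pi(\DD')\to\Pi(\DD)\to\Pi(\DD'')\to0$ is exact.
\item Fix $A$ and the dimensions of the $B_\sigma$. Being realized is an open condition on $(B_\sigma)$, and having a nonzero solution is a closed condition.
\end{enumerate}
\end{corollary}
\begin{proof}
(1) Take $G_0$-invariants in $0\to Q(\DD)\to A\otimes\wh\pi\to\Pi(\DD)\to0$, and use Proposition \ref{omega}(2),(3).

(2) By (1), a morphism $\Pi(\DD)\to\Pi(\DD')$ induces a linear map $u:A\to A'$. It is determined by $u$, by density. We must show that $u(B_\sigma)\subset B'_\sigma$. Let $\DD''=(A',(B'_\sigma+u(B_\sigma)))$. If $\lambda\in\Sol(\DD')$, then $\lambda u\in\Sol(\DD)$, and so $\lambda\in\Sol(\DD'')$. Thus $\DD''$ is realized and has the same solutions as $\DD'$. By Theorem \ref{key}, the spaces $Q(\DD')\subset Q(\DD'')$ are closed subspaces of $A'\otimes\wh\pi$. They have the same annihilator, so they are equal. Since $\Omega^0_\sigma\neq0$, we get $\DD''=\DD'$.

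(3) An extension of two closed embeddings is a closed embedding. Apply Theorem \ref{key} and the snake lemma.

(4) In local trivializations of the tautological bundles on the Grassmannians, $\Phi$ varies continuously in operator norm. Closed embeddings form an open set of operators, which gives the first claim.

For the second, let $\DD_i\to\DD$, and let $\lambda_i\in\Sol(\DD_i)$ be nonzero. After scaling and translating by $G$, we may assume that $\|\lambda_i\|\leq1$ and that the norms of the $\lambda_i$ on a fixed $A\otimes\pi_a$ are bounded below. A subsequence converges weakly to some $\lambda\neq0$. Since each $[\Omega^b_\sigma]$ is weakly closed, $\lambda\in\Sol(\DD)$.
\end{proof}

\section{Galois representations in the \'etale cohomology}
In \S\S\ref{fp}--\ref{nonadm}, $\DD$ is a realized datum and $\Pi=\Pi(\DD)$. We let $P^\circ$ be the unit ball of $A\otimes\wh\pi$ and $\Pi^\circ$ its image in $\Pi$, and we put $\ov\Pi=\Pi^\circ/\varpi_L$.

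\subsection{Finite presentation}\label{fp}
By Shotton's theorem \cite{Sho}, finitely presented smooth torsion representations of $G$ with a central character form an abelian category (see also \cite[\S1]{CDN3}). Equivalently, their finitely generated subrepresentations are finitely presented.

\begin{lemma}\label{finpres}
The representation $\ov\Pi$ is finitely presented over $G$, and hence over $k_L[\Gamma]$.
\end{lemma}
\begin{proof}
By Proposition \ref{omega}(4), there is a lattice $Q^\circ\subset Q(\DD)$, finitely generated modulo $\varpi_L$, with $\Phi(Q^\circ)\subset P^\circ$. Put $N=P^\circ/\Phi(Q^\circ)$. Each $N/\varpi_L^jN$ is finitely presented. By Theorem \ref{key}, the torsion of $N$ is killed by some $\varpi_L^j$, and the torsion-free quotient of $N$ is $\Pi^\circ$. Hence $\ov\Pi\simeq\varpi_L^jN/\varpi_L^{j+1}N$, which is a finitely generated subrepresentation of $N/\varpi_L^{j+1}N$. For the last assertion, note that the compact induction of a finite-dimensional $k_L$-representation of a vertex stabilizer is free of finite rank over $k_L[\Gamma]$.
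\end{proof}

The next lemma is a Banach version of M.~Hall's theorem on free groups. For the algebraic statement, compare \cite{RR}.

\begin{lemma}\label{hall}
Let $W\subset\Pi$ be a finite-dimensional subspace. There is a finite-dimensional unitary representation $\Lambda$ of $\Gamma$ and a continuous $\Gamma$-equivariant map $\Pi\to\Lambda$ that is injective on $W$.
\end{lemma}
\begin{proof}
Let $\gamma_i$ be free generators of $\Gamma$. Choose a finite presentation of $\ov\Pi$ over $k_L[\Gamma]$, with generators $x_j$. Let $\ov\Lambda\subset\ov\Pi$ be the span of the $\gamma x_j$, for $\gamma$ in a ball of the word metric. Take the ball so large that it contains the supports of the relations, and that $\ov\Lambda$ contains the image of $W\cap\Pi^\circ$.

Put $\ov\Lambda_i=\ov\Lambda\cap\gamma_i^{-1}\ov\Lambda$. Then $\ov\Pi$ is the quotient of $k_L[\Gamma]\otimes_{k_L}\ov\Lambda$ by the relations $\gamma_i\otimes x=1\otimes\gamma_ix$, for $x\in\ov\Lambda_i$. Indeed, these relations imply that $\gamma\otimes x_j=1\otimes\gamma x_j$ for all $\gamma$ in the ball, and so they imply the original relations.

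Extend each injection $\gamma_i:\ov\Lambda_i\to\ov\Lambda$ to an automorphism of $\ov\Lambda$. This makes $\ov\Lambda$ a $\Gamma$-module, with the standard resolution
$$0\to\bigoplus_ik_L[\Gamma]\otimes_{k_L}\ov\Lambda\to k_L[\Gamma]\otimes_{k_L}\ov\Lambda\to\ov\Lambda\to0.$$
We obtain a $\Gamma$-equivariant map $\ov\Pi\to\ov\Lambda$ that is the identity on $\ov\Lambda$. Its kernel is the free module $\bigoplus_ik_L[\Gamma]\otimes_{k_L}(\ov\Lambda/\ov\Lambda_i)$.

Lift a basis of this kernel to $\Pi^\circ$. This defines a map from a completed free $\so_L[\Gamma]$-module to $\Pi^\circ$ that is injective modulo $\varpi_L$. Its cokernel $\Lambda^\circ$ is complete and torsion-free, with reduction $\ov\Lambda$. Take $\Lambda=\Lambda^\circ[1/p]$.
\end{proof}

\subsection{The de Rham property}
\begin{proposition}\label{deRham}
The space $V(\DD)$ is finite-dimensional. It belongs to $\Rep_M$, and its datum is realized.
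\end{proposition}
\begin{proof}
Choose $v\neq0$ in $\pi$, and apply Lemma \ref{hall} to $W=A\otimes v$. We get an element of $(\Sol(\DD)\otimes\Lambda)^\Gamma$, and hence, by Proposition \ref{dictionary}(1), a map
$$V(\DD)\to(\HH\otimes\Lambda)^\Gamma.$$
This map is injective: projecting to $X^+(M)\wh\otimes\pi^*\otimes\Lambda$ and evaluating at $v$ gives the restriction of the injection $A\otimes X^+(M)\to\Lambda\otimes X^+(M)$.

The curve $\Gamma\backslash X$ is proper, and $\Lambda^\circ$ defines a local system on it. Since $\Gamma$ is free, the Hochschild--Serre sequence shows that $H^1_{\eet}(X_C,(\Lambda^\circ/p^j)(1))^\Gamma$ is a quotient of $H^1_{\eet}(\Gamma\backslash X_C,(\Lambda^\circ/p^j)(1))$. These are finite groups, with a number of generators bounded independently of $j$. So $(\HH\otimes\Lambda)^\Gamma$ is finite-dimensional, and so is $V(\DD)$.

Now $V(\DD)$ is the space of sections of the equivariant bundle attached to $\DD$ on the Fargues--Fontaine curve. Since this space is finite-dimensional, the bundle has no positive slope, and its sections are those of its part of slope $0$. That part is attached to a weakly admissible subobject $\DD'\subset\DD$; see \cite[Ch.~10]{FF} or \cite[\S4]{CF}. Thus $V(\DD)=V(\DD')$. Solutions of $\DD$ restrict to solutions of $\DD'$, so $\DD'$ is realized.
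\end{proof}

\begin{corollary}\label{occurs}
A representation $V$ occurs if and only if $V\in\Rep_M$ and $\DD_V$ is realized.
\end{corollary}
\begin{proof}
If $V\in\Rep_M$ and $\DD_V$ is realized, finitely many solutions are jointly injective on $A$. They embed $V\subset A\otimes X^+(M)$ in some $\HH^k$.

Conversely, suppose that $V$ occurs. Let $\DD$ be the quotient of $\DD_V$ by the common kernel of its solutions, with the image filtrations. It is realized. By Proposition \ref{dictionary}, every equivariant map $V\to\HH$ factors through $V(\DD)$, so $V\subset V(\DD)$. Proposition \ref{deRham} shows that $V\in\Rep_M$ and that its datum is a subobject of a realized datum.
\end{proof}

\subsection{Non-admissibility}\label{nonadm}
\begin{proposition}\label{notadm}
Suppose that $d\geq2$, and that $\DD$ is nonzero, realized and weakly admissible. Then $\Pi$ is not admissible.
\end{proposition}
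\begin{proof}
Let $G_s\subset{\rm SL}_2(F)$ be the principal congruence subgroup of level $p^s$, with $s$ large. It is a uniform pro-$p$ group of dimension $3d$. Put $m=\dim A$ and $n_s=\dim(\pi^\vee)^{G_s}$. Then $n_s\to\infty$. By Theorem \ref{key}, there is an exact sequence of weak duals
$$0\to\Pi^*\to A^*\otimes\wh\pi^*\to\bigoplus_\sigma B_\sigma^*\otimes\big((M_\sigma\otimes\wh\pi^*)/[\Omega^b_\sigma]\big)\to0.$$
The $G_s$-invariants of the middle term have dimension $mn_s$. Since $\Omega^b_\sigma$ has no smooth vectors, those of the right term have dimension at least $2dmn_s$. Hence
\begin{equation}\label{growth}
\dim_{k_L}H^1(G_s,\ov\Pi^*)\geq\dim_LH^1(G_s,\Pi^*)\geq(2d-1)mn_s,
\end{equation}
where $\ov\Pi^*$ is the profinite dual of $\ov\Pi$.

Suppose that $\Pi$ is admissible. Then $\ov\Pi$ is admissible and, by Lemma \ref{finpres}, finitely presented. Such a representation has finite length over $\ov k_L$; see \cite{Vig} and \cite[Introduction and \S1]{CDN3}. Its constituents are finitely presented, by Shotton's theorem. Since $F\ne\Q_p$, none of them is supersingular \cite{Sch,Wu}. By \cite{BL}, after enlarging $L$, each constituent is a principal series, a character, or a twist of the Steinberg representation.

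Let $I$ be induced from a character of a Borel subgroup. By Poincar\'e duality for $G_s$, the group $H^i(G_s,I^*)$ is dual to $H^{3d-i}(G_s,I)$. By Shapiro's lemma the latter vanishes for $i<d$, because the Borel subgroups of ${\rm SL}_2(F)$ have dimension $2d$. As $d\geq2$, we get $H^0(G_s,I^*)=H^1(G_s,I^*)=0$. It follows that $H^1$ of the dual of a twisted Steinberg representation has dimension $1$. For a character, it has dimension $3d$. So $\dim H^1(G_s,\ov\Pi^*)$ is bounded independently of $s$. This contradicts \eqref{growth}.
\end{proof}

\subsection{Main theorem}
\begin{proof}[Proof of Theorem \ref{intro2}]
Part (1) is contained in Corollary \ref{occurs}. By that corollary, occurring representations correspond to realized weakly admissible data. So (2) follows from Proposition \ref{dictionary}, Theorem \ref{key} and Corollary \ref{conseq}(1). Part (3) follows from Corollary \ref{conseq}(2),(3).

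A realized datum with $\sum\dim B_\sigma=d\dim A$ is weakly admissible: its bundle has degree $0$ and, by Proposition \ref{deRham}, no positive slope. An irreducible $V$ occurs as soon as $\Sol(\DD_V)\neq0$. So (4) follows from Corollary \ref{conseq}(4). Part (5) is Proposition \ref{notadm}.
\end{proof}

\section{Representations of dimension two}
For a family of lines $B=(B_\sigma\subset M_\sigma)$, write $V_B=V(L,B)$. These are the representations in Theorem \ref{intro1}. Spaces of solutions commute with finite extensions of $L$, so we may enlarge $L$ freely.

\subsection{Approximation by Hilbert modular forms}
Call $V_B$ \emph{modular} if it is the restriction to a decomposition group of the representation attached to a Hilbert newform of parallel weight $2$, over a totally real field having $F$ as a completion.

\begin{proposition}\label{dense}
Every $B$ is, after a finite extension of $L$, a limit of families $B'$ such that $V_{B'}$ is modular.
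\end{proposition}
\begin{proof}
We have $\det V_B=\varepsilon\chi$, where $\chi$ corresponds to the central character of $\pi$ and so has finite order. Choose a totally real field $k_0$ with a place $v$ such that $k_{0,v}=F$. By Grunwald--Wang, $\chi$ extends to a totally even character of $\sg_{k_0}$, of some finite order $N$. We still denote it by $\chi$.

Let $\zeta\in L$ be a primitive $2N$-th root of unity. Choosing a square root of each value of $\chi$, with $1^{1/2}=1$, gives a function $\chi^{1/2}:\sg_{k_0}\to\langle\zeta\rangle$. Put
$$a(g,h)=\chi^{1/2}(gh)\,\chi^{1/2}(g)^{-1}\chi^{1/2}(h)^{-1}\in\{\pm1\}.$$

\smallskip\noindent
{\em {\rm (i)} The moduli stack.} Let $E$ be a totally real field and $\mathfrak c$ a polarization module. The stack over $\Q$ of $\mathfrak c$-polarized abelian varieties with real multiplication by $\so_E$ is smooth and geometrically connected. It has real points, given by purely imaginary periods.

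Let $\mathscr N$ be its twist over $k_0$ by the cocycle $a$. A point of $\mathscr N$ over a field $k$ is such an abelian variety $J$ over $\ov k$, with a continuous family of semilinear automorphisms $\iota_g$, for $g\in\sg_k$, such that $\iota_g\iota_h=a(g,h)\iota_{gh}$. The twist becomes trivial over the totally real field cut out by $\chi$. So $\mathscr N$ is smooth and geometrically connected, and has points at every real place of $k_0$.

The maps $\iota_g\otimes\chi^{1/2}(g)$ form an ordinary descent datum on $J\otimes_\Z\Z[\zeta]$. They define an abelian scheme $\mathscr A$ over $\mathscr N$. Fix an embedding $E\to L$, and hence a map $E\otimes_\Q\Q(\zeta)\to L$. For $y\in\mathscr N(k)$, the corresponding component $V_y$ of the Tate module of $\mathscr A_y$ has dimension $2$ and determinant $\varepsilon\chi$.

\smallskip\noindent
{\em {\rm (ii)} A local point.} We show that, for suitable $E$ and $\mathfrak c$, there is an $x\in\mathscr N(F)$ with $V_x\simeq V_B$. The method is that of Volkov \cite{Vol}.

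Let $\mathscr E/{\bf F}_p$ be a supersingular elliptic curve whose Frobenius satisfies ${\rm Fr}^2=-p$. Let $\mathscr B$ be its geometric endomorphism algebra. For $w$ in the Weil group $W_F$, define $\deg w$ by letting $w$ act on $\ov{\bf F}_p$ as the $p^{\deg w}$-th power map. Let $r$ be the Weil--Deligne representation of $V_B$, so that $\det r=\chi p^{\deg}$. Put $r_0=\chi^{-1/2}r$.

Since $r$ is irreducible, its projective image is finite. So $p^{-\deg/2}r_0$ takes its values in a finite irreducible subgroup of ${\rm SL}_2(\ov L)$. This subgroup spans a totally definite quaternion algebra over the totally real field generated by its traces. Hence, for a large enough totally real $E\ni\sqrt p$, we may regard $r_0$ as taking values in $(\mathscr B\otimes_\Q E)^\times$. We take $E$ Galois over $\Q$, with $p$-adic completions containing $L$, and we replace $L$ by one of them, $E_{\mathfrak p}$.

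The elements $r_0(w){\rm Fr}^{-\deg w}$ have reduced norm $1$. They are trivial on $W_{F'}$, for a large enough finite Galois extension $F'/F$. They define an $a$-twisted semilinear action of $\Gal(F'/F)$, up to isogeny, on $\mathscr E\otimes_\Z\so_E$ over the residue field of $F'$. This action preserves the polarization.

For each $\mathfrak p'\mid p$, choose an embedding of $\zeta$ in $E_{\mathfrak p'}$. Multiplying the action by $\chi^{1/2}$ turns the $\mathfrak p'$-component of the rational Dieudonn\'e module into a $(\varphi,\sg_F)$-module with irreducible Weil--Deligne representation. For $\mathfrak p'=\mathfrak p$, it is the module of $V_B$. Give this component the filtration $B$, and give the others arbitrary families of lines. All these filtrations are weakly admissible, and they are stable under the twisted action.

By \cite{CF} and \cite{Kis}, the resulting filtered module comes from a $p$-divisible group over $\so_{F'}$. Only the isogeny class is needed here, so $p=2$ is allowed. By Serre--Tate, we obtain a formal lift of an abelian variety isogenous to $\mathscr E\otimes_\Z\so_E$. Lines are isotropic for the $E$-bilinear alternating form of the polarization. So a multiple of the polarization lifts, and the lift is algebraic. The action of $E$ and the twisted Galois action preserve the filtration, so they lift up to isogeny. Choose a lattice in the adelic Tate module that is stable under $\so_E$ and under the twisted action. This gives the point $x$, with $\mathfrak c$ its polarization module.

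\smallskip\noindent
{\em {\rm (iii)} Nearby points.} Let $Y\to\mathscr N$ be the frame bundle of $H^1_{\dr}(\mathscr A)$. It is a smooth and geometrically connected algebraic space, and points of $\mathscr N$ over fields lift to it. Lift $x$ to $Y(F)$.

Over $F'$, the restriction of $\mathscr A$ to a small enough closed polydisc about $x$ extends to an abelian scheme that is constant modulo $p$. So the fibers $\mathscr A_y$, for $y\in Y(F)$ near $x$, have the same reduction as $\mathscr A_x$, with the same actions. The Gauss--Manin connection identifies their de Rham cohomology with the crystalline cohomology of this reduction \cite{BO}. Hence $V_y\simeq V_{B(y)}$, where $B(y)$ depends continuously on $y$ and $B(x)=B$.

\smallskip\noindent
{\em {\rm (iv)} Globalization.} Apply Moret-Bailly's theorem \cite[Th.~1.3]{MB} to a dense open subscheme of $Y$. We get a totally real extension $k/k_0$ in which $v$ splits completely, and a point $y\in Y(k)$ that is as close as we wish to $x$ at a place above $v$.

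The representation $V_y$ of $\sg_k$ belongs to a compatible system of rank $2$ that is regular and totally odd. The system is irreducible, as one sees at $v$. Such a system becomes automorphic over a totally real Galois extension $k'/k$ \cite[Th.~5.4.1]{BLGGT}. A decomposition group of $k'/k$ at our place is solvable, so automorphy descends to its fixed field \cite[Lemma~2.2.2]{BLGGT}. That field has $F$ as a completion. So $V_{B(y)}$ is modular.
\end{proof}

\subsection{Occurrence}
\begin{lemma}\label{modular}
If $V_B$ is modular, it occurs.
\end{lemma}
\begin{proof}
This is the use of uniformization made in \cite[\S5]{CDN1}. Let $v$ be the given place of the totally real field. After a quadratic base change split at $v$, the field has even degree. Take the quaternion algebra ramified exactly at $v$ and at all infinite places but one. By Jacquet--Langlands and Carayol \cite{Car}, the group $H^1_{\eet}(S_C,L(1))$ of an associated Shimura curve $S$ contains $V_B\otimes\rho'$. Here $\rho'={\rm JL}(M')$ is an irreducible representation of $\check G$ of dimension $>1$.

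By \v Cerednik--Drinfeld \cite{BZ}, $S_C$ is a finite union of quotients $\Gamma_i\backslash\mathscr M_{n',C}$, compatibly with $W_F\times\check G$. The kernel of pullback to the curves $\mathscr M_{n',C}$ is $\bigoplus_iH^1(\Gamma_i,H^0)$, on which $\check G$ acts through the reduced norm. So $V_B$ embeds in the space $\HH$ attached to $M'$. Theorem \ref{fund}, applied to $M'$ after a twist, gives a nonzero equivariant map $V_B\to X^+(M')$. Hence $M'\simeq M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro1}]
By Proposition \ref{dense}, Lemma \ref{modular} and Theorem \ref{intro2}(4), every $V_B$ occurs. Parts (1) and (2) then follow from Theorem \ref{intro2}(2),(3). Part (3) is Theorem \ref{intro2}(5) if $F\neq\Q_p$, and \cite[Th.~0.2]{CDN1} if $F=\Q_p$.
\end{proof}

\begin{corollary}\label{large}
Choose bases $e_\sigma,e'_\sigma$ of the $M_\sigma$, and let $m\geq1$. For matrices $Z_\sigma\in{\rm M}_m(L)$, put
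$$B_\sigma=\{x\otimes e_\sigma+Z_\sigma x\otimes e'_\sigma:\ x\in L^m\}.$$
If the $Z_\sigma$ are small enough, the representation $V(L^m,(B_\sigma))$, of dimension $2m$, occurs. It is absolutely irreducible when the $Z_\sigma$ generate ${\rm M}_m(L)$, and this can be arranged for every $m$ if $F\neq\Q_p$.
\end{corollary}
\begin{proof}
For $A'\subset L^m$ we have $\dim\big(B_\sigma\cap(A'\otimes M_\sigma)\big)\leq\dim A'$, with equality if and only if $Z_\sigma A'\subset A'$. So the datum is weakly admissible, and its weakly admissible subobjects are the common invariant subspaces of the $Z_\sigma$. For $Z_\sigma=0$, it is a sum of copies of a datum from Theorem \ref{intro1}. Now apply Theorem \ref{intro2}(4).
\end{proof}

\end{document}
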